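# Sobolev submanifolds through compact subsets of $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the geometric form of Whitney's extension problem: how smooth can an embedded $k$-dimensional submanifold through a given compact set $E\subset\mathbb R^n$ be? Smoothness is measured in $W^m_p$, with $m\ge2$ and $k<p\le\infty$. We prove that the problem reduces to local trace problems for functions if and only if $k\le2$. For a set of $N$ points, the optimal smoothness can be tested to within a constant factor in $O(N\log N)$ operations if $k\le2$, and in polynomially many operations if $k=3$. If $k\ge5$, or if $k=4$ and $n=6$, it is NP-hard to approximate even within a power of $N$.

## 1. Introduction.

Let $k\ge1$ and $m\ge2$ be integers, and let $k<p\le\infty$. We write $W^m_p(\mathbb R^k)$ for the space of functions whose distributional derivatives of order at most $m$ lie in $L_p$. By Morrey's theorem these functions are of class $C^{m-1}$, and $W^m_\infty=C^{m-1,1}$. We may therefore speak of submanifolds of class $W^m_p$ and require them to pass through prescribed points.

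**Problem 1.1.** *Let $n>k$ and let $E\subset\mathbb R^n$ be a nonempty compact set. Does $E$ lie on an embedded $k$-dimensional submanifold of class $W^m_p$? How smooth can this submanifold be? If $E$ is finite, how much work does it take to find out?*

If the submanifold must be a graph over a given plane, this is Whitney's extension problem [W] for functions, which is well understood.

- For $C^{m-1,1}$ and $C^m$ it was solved by Fefferman [F1, F2], after work of Glaeser, Brudnyi and Shvartsman, and Bierstone, Milman and Pawłucki.
- For $m=k=2$ and $2<p<\infty$, Israel [I] constructed linear extension operators, and Shvartsman [S] expressed the trace norm through Menger curvatures. Yang, Yuan and Zhao [YYZ] recently treated $1<p<2$.
- Fefferman, Israel and Luli [FIL1] treated all $m$ and $k$ with $k<p<\infty$. Efficient algorithms are given in [FK] and [FIL2].

The version without distinguished coordinates belongs to the open problems of this subject; see Fefferman's survey [F3]. The work on it known to us concerns approximation or dense data. Fefferman, Mitter and Narayanan [FMN] test whether a distribution lies near a manifold of given reach and volume, in time exponential in the volume. Fefferman, Ivanov, Kurylev, Lassas and Narayanan [FIKLN] reconstruct a manifold from a set that is close to $k$-dimensional disks at a fixed scale, so that the data determine the tangent planes. For an arbitrary set the tangent planes have to be chosen, and this choice is the subject of the present paper.

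We first make the problem quantitative. A *plane* is a $k$-dimensional linear subspace of $\mathbb R^n$. We identify planes with their orthogonal projections, and give the set $\mathbb G$ of all planes the operator norm distance. Balls $B(x,r)$ are open and Euclidean. For a plane $T$ and a map $F:\{u\in T:|u|<2r\}\to T^\perp$, put
$$\|F\|_r=\sum_{j=2}^m r^{\,j-1-k/p}\,\|\nabla^jF\|_{L_p(|u|<2r)} .$$
An *$r$-sheet at $x$ with tangent plane $T$* is a set
$$\Gamma=\{x+u+F(u):u\in T,\ |u|<2r\},\qquad F(0)=0,\quad\nabla F(0)=0,\quad\|F\|_r\le1 .$$
A set $M$ is *$r$-regular at $x$* if it coincides in $B(x,r)$ with an $r$-sheet at $x$. Let $\mathcal A_r(x)$ be the set of tangent planes of those $r$-sheets at $x$ that contain $E\cap B(x,r)$.

Submanifolds are embedded, $k$-dimensional and without boundary. They need not be connected. We attach three numbers to $E$.

- $\rho(E)$ is the supremum of those $r$ for which some submanifold $M\supset E$ is $r$-regular at every point of $E$.
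- $\bar\rho(E)$ is the supremum of those $r$ for which some *compact* submanifold $M\supset E$ is $r$-regular at each of its points.
- $\rho_{\rm loc}(E)$ is the supremum of those $r$ for which $\mathcal A_r(x)\neq\emptyset$ for every $x\in E$.

An empty supremum is $0$. Clearly $\bar\rho\le\rho\le\rho_{\rm loc}$. For $m=2$ and $p=\infty$, the number $\bar\rho(E)$ is comparable to the largest reach of a compact submanifold through $E$.

The local quantity is an ordinary trace norm in disguise. For a plane $\Pi$, let $\lambda(x,r,\Pi)$ be the infimum of $\|F\|_{W^m_p(\Pi)}$ over all $F:\Pi\to\Pi^\perp$ whose graph contains $r^{-1}(E\cap B(x,r)-x)$. It equals $\infty$ if there is no such $F$. Lemma 3.3 gives
$$\rho_{\rm loc}(E)\sim\sup\{r:\ \inf_\Pi\lambda(x,r,\Pi)\le1\ \text{ for all }x\in E\}.\tag{1.1}$$
Here and below, $c$, $C$ and the constants in $\sim$ depend only on $m,n,p$ unless stated otherwise.

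Our main result determines when local solvability suffices.

**Theorem 1.2.** *Let $1\le k<n$, $m\ge2$ and $k<p\le\infty$.*

*(i) If $k\le2$, then $\rho(E)\sim\rho_{\rm loc}(E)$ for every compact $E\subset\mathbb R^n$. If $k=1$, or if $k=2$ and $n\ge5$, then also $\bar\rho(E)\sim\rho_{\rm loc}(E)$.*

*(ii) If $k\ge3$, there is a compact $E\subset\mathbb R^n$ with $\rho_{\rm loc}(E)>0$ that lies on no $C^1$ submanifold.*

The finiteness principle has the same threshold.

**Theorem 1.3.** *Let $p=\infty$. If $k\le2$, there is $q=q(m,n)$ such that*
$$\rho(E)\sim\inf\{\rho(S):S\subset E,\ \#S\le q\}$$
*for every compact $E$. If $k\ge3$, this fails for every $q$, even among finite sets $E$.*

In every dimension, what is missing from local solvability is a Hölder selection of the nonconvex set-valued mapping $\mathcal A_r$. Put $\alpha=1-k/p$.

**Theorem 1.4.** *For every $k$, the number $\rho(E)$ is comparable to the supremum of those $r$ for which one can choose $T(x)\in\mathcal A_r(x)$, $x\in E$, with*
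$$\|T(x)-T(y)\|\le(|x-y|/r)^\alpha\qquad(x,y\in E).$$
*If $n\ge2k+1$, then $\bar\rho(E)\sim\rho(E)$.*

We turn to finite sets. To *test* $\rho$ means, given $E$ and $r>0$, to return one of the statements "$\rho(E)\le r$" or "$\rho(E)\ge cr$" that is true. Bisection over dyadic values of $r$ then locates $\rho(E)$ up to a constant factor. We count operations on real numbers as in [FK] and [FIL2].

**Theorem 1.5.** *Let $\#E=N\ge2$.*

*(i) If $k\le2$, then $\rho$ can be tested in $CN\log N$ operations. So can $\bar\rho$, provided $(k,n)\ne(2,4)$.*

*(ii) If $k=3$, then $\rho$ can be tested in $N^C$ operations.*

**Theorem 1.6.** *Let $n>k\ge5$, or let $(k,n)=(4,6)$. Fix $\gamma>0$. Given a set $E\subset\mathbb Q^n$ of $N$ points and a rational $r>0$, it is NP-hard to distinguish between*
$$\rho(E)\ge r\qquad\text{and}\qquad\rho(E)\le r\,N^{-1/5+\gamma}.$$
*For $k\ge5$ the first alternative may be replaced by $\bar\rho(E)\ge r$.*

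So, unless P = NP, the efficient interpolation theory of [FK] and [FIL2] has no counterpart for manifolds of general dimension.

**Remark 1.7.** Let $k=m=2$, let $2<p<\infty$, and let $E$ be finite. Add three fixed points of the circle $|u|=2$, with value zero, to the data defining $\lambda(x,r,\Pi)$. A cutoff argument shows that $\lambda(x,r,\Pi)$ is comparable to the sum of the $L^2_p(\mathbb R^2)$ trace norms of the components of these data. Thus (1.1), Theorem 1.2 and the main theorem of [S] give an explicit criterion, in terms of Menger curvatures, for a finite set to lie on a $W^2_p$ surface of prescribed regularity. ◁

**Remark 1.8.** Our constructions preserve the class $C^m$. Hence, for $k\le2$, a compact set that lies locally on $C^m$ submanifolds lies on a single one. The local question is answered in [F2]. ◁

**Remark 1.9.** We use several known ideas.

- Defining a manifold as the zero set of a patched section of an approximate normal bundle comes from [FMN]. A $C^1$ criterion through continuous plane fields is given by Bonatti and Crovisier [BC].
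- The perturbation by colour classes in Section 4 is a simple case of Donaldson's method [D].
- The weights in Section 5 adapt sliver exudation [CDEFT].
- Encoding hard problems in extension problems for maps is familiar from [CKMVW]. ◁

**Remark 1.10.** We do not determine the complexity of testing $\rho$ for $k=4$, $n\neq6$. For $\bar\rho$ we leave open $(k,n)=(2,4)$, the case $k=3$ with $n\le6$, and the case $k=4$. ◁

## 2. Plan of the proofs.

In **Section 3** we study the sets $\mathcal A_r(x)$. Two facts are essential. Any two of their planes can be joined by a path of admissible planes. If two of them are noticeably different, then all planes containing a certain $(k-1)$-dimensional subspace are admissible at a smaller radius.

In **Section 4** we glue sheets whose tangent planes vary slowly, and close up the resulting manifold. This proves Theorem 1.4.

In **Section 5** we replace $E$ by a simplicial complex all of whose simplices are thick. A $j$-simplex determines $j$ directions of every admissible plane near it. In particular, a $k$-simplex determines the whole plane.

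For $k\le2$ it therefore suffices to choose planes along the edges, which is always possible. This is done in **Section 6**. For $k=3$ each triangle may carry an obstruction in a fundamental group. These obstructions form a linear system, which we solve in **Section 7**.

For larger $k$ there are obstructions in a second homotopy group, whose signs depend on choices of orientation. In **Section 8** we use these signs to encode a satisfiability problem.

All statements are invariant under dilations, and we rescale freely.

## 3. Sheets and their tangent planes.

**3.1. Changes of coordinates.** If $F$ defines an $r$-sheet, then Morrey's inequality and the definition of $\|F\|_r$ give
$$|\nabla F(u)-\nabla F(u')|\le C(|u-u'|/r)^\alpha,\qquad\|F\|_s\le(s/r)^\alpha\|F\|_r\quad(s\le r).\tag{3.1}$$
In particular $\mathcal A_r(x)\subset\mathcal A_s(x)$ for $s\le r$.

**Lemma 3.1.** *Let $G$ be a map of bounded $C^1$ norm on a ball of fixed radius in $\mathbb R^k$. Suppose that*
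$$\nabla G=H\big(u,\,G,\,(F_i\circ h_i)_i,\,((\nabla F_i)\circ h_i)_i\big),$$
*where $H$ is smooth with bounded derivatives and the finitely many maps $F_i$ are bounded in $W^m_p$. Suppose also that each $h_i$ is an affine function of $(u,G(u))$ and is bi-Lipschitz as a function of $u$. Then $G$ is bounded in $W^m_p$, in terms of the assumed bounds.*

*Proof.* The $F_i$ are bounded in $C^{m-1}$. By induction on the order, so is $G$. Differentiating the equation $m-2$ times expresses $\nabla^{m-1}G$ as a smooth function of $u$, of $\nabla^jG$ with $j\le m-2$, and of $(\nabla^jF_i)\circ h_i$ with $j\le m-1$. All these arguments are bounded in $L_\infty\cap W^1_p$, since bi-Lipschitz substitutions preserve $W^1_p$. Hence so is $\nabla^{m-1}G$. ∎

**Lemma 3.2.** *Let $X$ map the unit ball of $\mathbb R^k$ to $\mathbb R^n$, with $\|X-X(0)\|_{W^m_p}\le K$ and $|X(u)-X(u')|\ge|u-u'|/K$. Let $\Gamma$ be its image and let $x=X(0)$.*

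*If $T_x\Gamma$ is the graph over $\Pi$ of a linear map of norm at most $K$, then $\Gamma-x$ coincides in $B(0,c)$ with the graph over $\Pi$ of a map of $W^m_p$ norm at most $C$. Moreover $\Gamma$ is $c$-regular at $x$. Here $c$ and $C$ also depend on $K$.*

*Proof.* Since $\nabla X$ is Hölder continuous, $\Pi(X-x)$ has a bi-Lipschitz $C^1$ inverse $G$ on a ball of radius $c$, and $\nabla G=(\Pi(\nabla X)\circ G)^{-1}$. Apply Lemma 3.1 to the pair $(G,X\circ G)$. Points of $\Gamma$ near $x$ have parameters near $0$, so they lie on the resulting graph. For the last assertion take $\Pi=T_x\Gamma$ and decrease the radius, using (3.1). ∎

Let $T\in\mathcal A_r(x)$, and let $y\in E$ satisfy $s=|y-x|\le cr$. By (3.1), and by Lemma 3.2 applied at $y$,
$$\operatorname{dist}(y-x,T)\le Cs\,(s/r)^\alpha,\qquad\operatorname{dist}\big(T,\mathcal A_{cr}(y)\big)\le C(s/r)^\alpha.\tag{3.2}$$

**3.2. Admissible planes.**

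**Lemma 3.3.** *(a) If $T\in\mathcal A_R(x)$, $\|T-\Pi\|\le1/4$ and $r\le cR$, then*
$$\lambda(x,r,\Pi)\le C\big(\|T-\Pi\|+(r/R)^\alpha\big).$$

*(b) If $\lambda(x,r,\Pi)<t\le K$, then $\mathcal A_{c(K)r}(x)$ contains a plane within $Ct$ of $\Pi$.*

*Proof.* (a) Take $r=1$. By Lemma 3.2, near $x$ the sheet is the graph over $\Pi$ of a map $G$ with $G(0)=0$, $|\nabla G(0)|\le C\|T-\Pi\|$ and $\|G\|_{cR}\le C$. By (3.1), the $W^m_p$ norm of $G$ on $\{|u|<2\}$ satisfies the stated bound. Multiply $G$ by a cutoff function.

(b) A map of norm less than $t$ has gradient at most $Ct$. Apply Lemma 3.2 to its graph. ∎

This proves (1.1).

Any two planes $T,T'$ are graphs of linear maps $S,S'$ of norm at most $1$ over a common plane, namely the span of the bisectors of their principal vectors. Fix any plane $\Pi$ over which these norms are at most $2$. We call the path of graphs of $(1-t)S+tS'$, $0\le t\le1$, a *segment* from $T$ to $T'$. Its speed is at most $C\|T-T'\|$.

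**Lemma 3.4.** *If $T$ and $T'$ lie within $\varepsilon\le c$ of $\mathcal A_r(x)$, then a segment joining them lies within $C\varepsilon$ of $\mathcal A_{cr}(x)$.*

*Proof.* Take two sheets whose tangent planes are within $\varepsilon$ of $T$ and $T'$. By Lemma 3.2, near $x$ they are graphs of maps $F,F'$ over $\Pi$. Every point of $E\cap B(x,cr)$ lies on both graphs, and hence on the graph of $(1-t)F+tF'$. This graph is $cr$-regular at $x$ by Lemma 3.2. ∎

**Lemma 3.5.** *Suppose that $\mathcal A_r(x)$ contains two planes at distance at least $\varepsilon$. Then there is a subspace $L$ of dimension $k-1$ such that every plane containing $L$ belongs to $\mathcal A_{c(\varepsilon)r}(x)$.*

*Proof.* Take $r=1$, and represent the two sheets by $F,F':\Pi\to\Pi^\perp$ as above. For a suitable unit vector $e$, the function $\psi=\langle F-F',e\rangle$ satisfies $|\nabla\psi(0)|\ge c\varepsilon$. Put
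$$b=\frac{\nabla\psi(0)}{|\nabla\psi(0)|},\qquad X(u)=x+u+F(u),\qquad L=dX(0)(\Pi\cap b^\perp).$$
Given a unit vector $a\perp L$, set
$$X_a(u)=X(u)+\psi(u)\,\frac{a-dX(0)b}{|\nabla\psi(0)|}.$$
Then $dX_a(0)$ agrees with $dX(0)$ on $\Pi\cap b^\perp$ and sends $b$ to $a$. Its range is $L\oplus\mathbb Ra$, and it does not decrease lengths.

The $W^m_p$ norm of $X_a-x$ is at most $C/\varepsilon$, so Lemma 3.2 applies on a ball of radius $c(\varepsilon)$. The image of $X_a$ contains the points of $E$ near $x$, because $\psi$ vanishes at their parameters. ∎

**3.3. Theorem 1.4: necessity.** Let $M\supset E$ be $r$-regular at the points of $E$. Then $T_xM\in\mathcal A_r(x)$, and (3.1) gives
$$\|T_xM-T_yM\|\le C(|x-y|/r)^\alpha\qquad(x,y\in E).\tag{3.3}$$
Replacing $r$ by $cr$, we obtain the required selection.

## 4. Gluing sheets.

**Proposition 4.1.** *There is $\varepsilon_0>0$ with the following property. Suppose that $T:E\to\mathbb G$ satisfies*
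$$\operatorname{dist}(T(x),\mathcal A_r(x))\le\varepsilon_0,\qquad\|T(x)-T(y)\|\le\varepsilon_0\ \text{ whenever }|x-y|\le r.$$
*Then $\rho(E)\ge cr$. Moreover, $\bar\rho(E)\ge cr$ in each of the following cases:*

*(a) $n\ge2k+1$;*

*(b) there are unit vectors $\nu(x)\perp T(x)$ with $|\nu(x)-\nu(y)|\le\varepsilon_0$ whenever $|x-y|\le r$.*

**4.1. A manifold near $E$.** Rescale so that $r=\varepsilon_0^{-1/\alpha}$. Put $d(z)=\operatorname{dist}(z,E)$ and $U=\{d<1\}$.

Let $\{x_i\}$ be a maximal $1$-separated subset of $E$. Choose smooth functions $\theta_i\ge0$, supported in $B(x_i,3)$, with sum $1$ on $U$ and with bounded derivatives. Choose also a smooth function $\chi$ with bounded derivatives, equal to $1$ on $E$ and to $0$ where $d\ge1/8$.

At each $x_i$ take an $r$-sheet containing $E\cap B(x_i,r)$, with tangent plane $T_i$ within $2\varepsilon_0$ of $T(x_i)$. Its defining map $F_i$ has $W^m_p$ norm $O(\varepsilon_0)$ on $\{|u|<10\}$. Put $Q_i=I-T_i$ and
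$$\phi_i(z)=Q_i(z-x_i)-\chi(z)F_i\big(T_i(z-x_i)\big).$$
For $z\in U$, the eigenvalues of $\sum\theta_i(z)Q_i$ are within $O(\varepsilon_0)$ of $0$ or $1$. Let $Q(z)$ be the spectral projection belonging to those near $1$. Define
$$M_0=\Big\{z\in U:\ Q(z)\sum_i\theta_i(z)\phi_i(z)=0\Big\}.\tag{4.1}$$
Each $\phi_i$ vanishes on $E\cap\operatorname{supp}\theta_i$, so $E\subset M_0$.

Fix $x\in E$ and put $Q_x=I-T(x)$. For every $i$ such that $\operatorname{supp}\theta_i$ meets $B(x,1)$, we have $Q_i=Q_x+O(\varepsilon_0)$ and $Q_i(x-x_i)=O(\varepsilon_0)$. Hence, in $C^1(B(x,1))$,
$$Q(z)=Q_x+O(\varepsilon_0),\qquad\Psi(z):=Q_xQ(z)\sum\theta_i(z)\phi_i(z)=Q_x(z-x)+O(\varepsilon_0).\tag{4.2}$$
The projection $Q_x$ is injective on the range of $Q(z)$. Thus $M_0\cap B(x,1)$ is the zero set of the map $\Psi$, which takes values in $T(x)^\perp$.

By (4.2), $M_0$ is a $C^1$ submanifold. Near each of its points in $B(x,3/4)$, it is the graph over a disk of radius $c$ in $T(x)$ of a map $G$ with slope $O(\varepsilon_0)$. The projections of this graph to the planes $T_i$ are bi-Lipschitz. So Lemma 3.1 applies to the equation for $\nabla G$ obtained by implicit differentiation.

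It follows that $M_0$ is $c$-regular wherever $d<3/4$. In particular $\rho(E)\ge c$. Where $1/8<d<3/4$ the maps $F_i$ do not enter (4.1), so there $M_0$ is smooth with bounded derivatives.

**4.2. Closing up.** We first construct a smooth function $g$ and a smooth vector field $v$ on $U$, with bounded derivatives, such that $g\ge1$ where $d\le1/4$, $g\le-1$ where $d\ge1/2$, and
$$|g(z)|+|(T_zM_0)\nabla g(z)|\ge c_1,\qquad\operatorname{dist}(v(z),T_zM_0)\ge c_1\qquad(z\in M_0).\tag{4.3}$$
The constant $c_1$ will not depend on $\varepsilon_0$.

Start with a function $g$ satisfying the first two inequalities with $\pm2$ in place of $\pm1$. In case (b) take $v=\sum\theta_i\nu(x_i)$, which needs no modification. In case (a) start with $v=0$.

Split the net into a bounded number of $10$-separated classes and treat them in turn. At step $l$ we are given a tolerance $\delta_l$. For $x_i$ in class $l$, put $D_i=\{u\in T_i:|u|\le2\}$. Evaluating at $x_i+u$, consider the two maps on $D_i$
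$$u\mapsto\big(g-\langle u,\nabla g\rangle,\ T_i\nabla g\big)\in\mathbb R\times T_i,\qquad u\mapsto Q_iv\in T_i^\perp .$$
They are $C$-Lipschitz. The first target has dimension greater than $k$, and so does the second in case (a). Hence the $\delta'$-neighbourhood of each image has volume at most $C\delta'$. With $\delta_l'=c\delta_l^{\,n}$, a translation of length at most $\delta_l$ therefore moves the image to distance at least $\delta_l'$ from the origin.

We realize these translations by adding an affine function to $g$ and a constant vector to $v$. Both are multiplied by a cutoff that equals $1$ near $\overline{B(x_i,2)}$ and is supported in $B(x_i,3)$. Afterwards
$$|g|+|T_i\nabla g|\ge\delta_l'/3,\qquad|Q_iv|\ge\delta_l'\qquad\text{on }x_i+D_i .$$
Take $\delta_1$ small and $\delta_{l+1}=c\delta_l'$. Then the later steps lose at most half of these bounds.

By (4.2), every point of $M_0$ lies within $O(\varepsilon_0)$ of some disk $x_i+D_i$, and its tangent plane lies within $O(\varepsilon_0)$ of $T_i$. For small $\varepsilon_0$ this proves (4.3).

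Now fix a smooth embedded curve $\mathcal U\subset\mathbb R^2$ consisting of the two rays $[1,\infty)\times\{0,1\}$ and an arc in $[0,1]^2$ joining them. For a small constant $\eta$, put
$$\widetilde M=\{(z,t)\in M_0\times\mathbb R:(g(z),t)\in\eta\,\mathcal U\},\qquad M=\{z+tv(z):(z,t)\in\widetilde M\}.$$
The set $\widetilde M$ is compact and contains $E\times\{0\}$. Where $g>\eta$, it consists of two parallel copies of $M_0$. Where $|g|<2\eta$, the manifold $M_0$ is smooth with bounded derivatives, and by (4.3) the map $(z,t)\mapsto(g(z),t)$ is a uniform submersion on $M_0\times\mathbb R$. So $\widetilde M$ is $c$-regular in $\mathbb R^{n+1}$ at each of its points.

Let $(z,t),(z',t')\in\widetilde M$, and let $\Delta$ be the difference of their images. If $|z-z'|\ge1/8$, then $|\Delta|\ge|z-z'|/2$. Otherwise take $x\in E$ nearest to $z$. By (4.2) and (4.3),
$$|Q_x\Delta|\ge\tfrac12c_1|t-t'|-C(\varepsilon_0+\eta)|z-z'|,\qquad|\Delta|\ge\tfrac12|z-z'|-C|t-t'|.$$
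If $\varepsilon_0$ and $\eta$ are small compared with $c_1$, these inequalities show that $(z,t)\mapsto z+tv(z)$ is bi-Lipschitz on $\widetilde M$. By Lemma 3.2, $M$ is a compact submanifold that is $c$-regular everywhere. It contains $E$. Proposition 4.1 is proved. ∎

Applying the proposition with radius $\varepsilon_0^{1/\alpha}r$ proves the sufficiency in Theorem 1.4. Applying it to the tangent planes of a given manifold, and using (3.3), gives the next statement. It completes the proof of Theorem 1.4.

**Corollary 4.2.** *Let $M\supset E$ be $r$-regular at the points of $E$. Suppose that $n\ge2k+1$, or that $M$ is a two-sided hypersurface in a subspace of dimension $k+1$. Then $\bar\rho(E)\ge cr$.*

## 5. A complex of thick simplices.

Let $\{x_i\}$ be a maximal $1$-separated subset of $E$.

**Lemma 5.1.** *There are a constant $\vartheta>0$, a simplicial complex $\mathcal K$ with vertices $x_i$, and a map $\kappa:E\to|\mathcal K|$ with the following properties.*

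*(i) The barycentric coordinates $t_i(x)$ of $\kappa(x)$ are $C$-Lipschitz, and $t_i(x)=0$ if $|x-x_i|\ge2$. Simplices have diameter at most $4$.*

*(ii) For every simplex $\sigma$, we have $\big|\sum_{i\in\sigma}\mu_ix_i\big|\ge c|\mu|$ whenever $\sum_{i\in\sigma}\mu_i=0$.*

*(iii) If $E\cap B(x_i,10)$ lies within $\vartheta$ of an affine $2$-plane, then each edge at $x_i$ belongs to at most two triangles.*

*Proof.* Given weights $\omega_i\in[0,1/2]$, put $\pi_i(x)=|x-x_i|^2-\omega_i$ and $\pi_*=\min_i\pi_i$. Let $t_i(x)$ be proportional to $(\vartheta-\pi_i(x)+\pi_*(x))_+$, with sum $1$. The simplices of $\mathcal K$ are the subsets of the sets $\{i:t_i(x)>0\}$, $x\in E$. We call such an $x$ a *witness* of the simplex. Property (i) is immediate. It remains to choose the weights and $\vartheta$.

For each set $\sigma$ of at least two net points with diameter at most $8$, fix a point $x_\sigma\in\sigma$ and put
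$$e_\sigma(\mu)=\Big|\sum\mu_i\Big|+\Big|\sum\mu_i(x_i-x_\sigma)\Big|.$$
Fix a unit vector $\mu^\sigma$ minimizing $e_\sigma$ up to an error $\vartheta$, and set $\Lambda_\sigma=\sum\mu_i^\sigma\pi_i(x_\sigma)$. Expanding the squares gives
$$\sum\mu_i^\sigma\pi_i(x)=\Lambda_\sigma+O\big(e_\sigma(\mu^\sigma)\big)\qquad(|x-x_\sigma|\le10).\tag{5.1}$$

We choose the weights so that $|\Lambda_\sigma|\ge c_0$ for all $\sigma$, with $c_0$ independent of $\vartheta$. Assign each $\sigma$ to a vertex at which $|\mu^\sigma_i|$ is largest. Split the net into a bounded number of $10$-separated classes, and start with all weights equal to zero.

For $x_i$ in class $l$, choose $\omega_i\in[0,\delta_l]$ so that $|\Lambda_\sigma|\ge c\delta_l$ for the boundedly many $\sigma$ assigned to it. This is possible because each of them excludes only a short interval. Take $\delta_1=1/2$ and $\delta_{l+1}=c'\delta_l$ with $c'$ small. Then the later choices lose at most half of these bounds.

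If $x$ is a witness of $\sigma$, then $\pi_i(x)=\pi_*(x)+O(\vartheta)$ for $i\in\sigma$. By (5.1), $c_0\le C(e_\sigma(\mu^\sigma)+\vartheta)$. For small $\vartheta$ this gives $\min_{|\mu|=1}e_\sigma(\mu)\ge c$, with $c$ independent of $\vartheta$. This proves (ii).

For (iii), suppose that an edge $\{x_0,x_1\}$ at $x_i$ lies in three triangles. After projection to the $2$-plane, two of the opposite vertices, say $x_2$ and $x_3$, lie on the same side of the edge. By (ii), they lie at distance at least $c$ from its line.

Let $\sigma=\{x_0,\dots,x_3\}$ and $\mu=\mu^\sigma$. Then $e_\sigma(\mu)=O(\vartheta)$. Both triangles are thick, so $|\mu_2|,|\mu_3|\ge c$. Pairing $\mu$ with the signed distance from the line shows that $\mu_2$ and $\mu_3$ have opposite signs.

At a witness of $\{x_0,x_1,x_2\}$, formula (5.1) gives $\Lambda_\sigma=\mu_3(\pi_3-\pi_*)+O(\vartheta)$. Hence $\Lambda_\sigma$ has the sign of $\mu_3$. The other triangle shows that it has the sign of $\mu_2$, a contradiction. ∎

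Let $L_\sigma$ be the linear span of the edges of a simplex $\sigma$. By (ii), $\dim L_\sigma=\dim\sigma$.

Fix a constant $\varepsilon$ that is small compared with $\varepsilon_0$ and $\vartheta$. We call a plane *admissible* at $x\in E$ if it lies within $C\varepsilon$ of $\mathcal A_s(x)$ for some $s\ge c\,\varepsilon^{-1/\alpha}$. The constants here and in $O(\varepsilon)$ are independent of $\varepsilon$, and will change only a bounded number of times. From (3.2), Lemma 3.4 and Lemma 5.1(ii) we obtain three facts.

**(A1)** If $T$ is admissible at $x$ and $y\in E\cap B(x,10)$, then $T$ is admissible at $y$ and $\operatorname{dist}(y-x,T)=O(\varepsilon)$.

**(A2)** A segment joining two planes admissible at $x$ consists of planes admissible at $x$.

**(A3)** If $T$ is admissible at a vertex of $\sigma$, then every unit vector of $L_\sigma$ lies within $O(\varepsilon)$ of $T$. Thus $\dim\sigma\le k$, and $\|T-L_\sigma\|=O(\varepsilon)$ if $\dim\sigma=k$.

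**Proposition 5.2.** *Let $T:|\mathcal K|\to\mathbb G$ be $C$-Lipschitz on each simplex. Suppose that its values on each simplex are admissible at the vertices of that simplex. Then $\rho(E)\ge c$. If $T$ also has a unit normal field that is $C$-Lipschitz on each simplex, then $\bar\rho(E)\ge c$.*

*Proof.* For nearby $x,y\in E$, normalize the vector $(\min\{t_i(x),t_i(y)\})_i$ to have sum $1$. The resulting point of $|\mathcal K|$ lies within $C|x-y|$ of both $\kappa(x)$ and $\kappa(y)$, and shares a simplex with each of them. Hence $T\circ\kappa$ is $C$-Lipschitz, and likewise for the normal field. By (A1), $T(\kappa(x))$ is admissible at $x$. Apply Proposition 4.1 with a small constant $r$. ∎

## 6. Proofs of Theorems 1.2 and 1.3.

**6.1. Curves and surfaces.** Let $k\le2$. Take any $r<\rho_{\rm loc}(E)$ and rescale so that $r=\varepsilon^{-1/\alpha}$. Choose $T_i\in\mathcal A_r(x_i)$ at each vertex of $\mathcal K$.

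On each edge define $T$ to be a segment joining the planes at its ends. Its values are admissible by (A1) and (A2).

By (A3), the only other simplices are triangles, and these occur only if $k=2$. On the boundary of a triangle $\sigma$, all values of $T$ lie within $O(\varepsilon)$ of $L_\sigma$. Extend $T$ over $\sigma$ by coning in a chart of $\mathbb G$. The new values lie within $O(\varepsilon)$ of the planes at the vertices, so they are admissible.

Proposition 5.2 gives $\rho(E)\ge c$. Hence $\rho(E)\ge c\,\rho_{\rm loc}(E)$. The assertions about $\bar\rho$ follow from Corollary 4.2, since every curve in $\mathbb R^2$ is two-sided. This proves Theorem 1.2(i). ∎

**6.2. The finiteness principle.** Let $p=\infty$. Fefferman's theorem [F1] provides $q_0$ and $C_0$, depending only on $m$ and $k$, with the following property. A function on a subset of $\mathbb R^k$ has a $W^m_\infty$ extension of norm at most $C_0t$ whenever each of its restrictions to at most $q_0$ points has one of norm at most $t$.

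Let $\mathcal N$ be a finite $1/4$-net in $\mathbb G$, and put $q=1+n(q_0+2)\,\#\mathcal N$. Suppose that $\rho(S)>R$ for all $S\subset E$ with $\#S\le q$. We may take $R$ to be a large constant. By Lemma 3.3(a), for every such $S$ and every $x\in S$ there is $\Pi\in\mathcal N$ for which the quantity $\lambda(x,1,\Pi)$ of the set $S$ is at most a constant $C_1$.

Fix $x\in E$, and suppose that for the set $E$ we have $\lambda(x,1,\Pi)>C_2$ for all $\Pi\in\mathcal N$, with $C_2$ large. Apply Fefferman's theorem to each component. For each $\Pi$ we find at most $n(q_0+2)$ points of $E\cap B(x,1)$ that already force $\lambda(x,1,\Pi)>C_1$. (If the data do not form a graph over $\Pi$, two points suffice.) The union of these sets, together with $x$, contradicts the previous paragraph.

So Lemma 3.3(b) gives $\rho_{\rm loc}(E)\ge c$. For $k\le2$, Theorem 1.2(i) now gives $\rho(E)\ge c$. The opposite inequality in Theorem 1.3 is trivial.

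**6.3. Higher dimensions.** Let $k\ge3$. In $\mathbb C\times\mathbb C\times\mathbb R^{k-3}=\mathbb R^{k+1}\subset\mathbb R^n$, put
$$E=\Big(\{(z,0):|z|\le1\}\cup\{(z,t\sqrt z):|z|=1,\ -1\le t\le1\}\Big)\times[0,1]^{k-3}.$$
The part of $E$ with $z\ne0$ lies on the smooth manifold $\{(z,y):z\neq0,\ y\in\mathbb R\sqrt z\}\times\mathbb R^{k-3}$. Near $z=0$ the set $E$ is flat. Hence $\rho_{\rm loc}(E)>0$.

No continuous field of planes on $E$ contains all limits of secant directions. Indeed, over the disk $\{(z,0,0):|z|\le1\}$ such a field would be the sum of $\mathbb C\times0\times\mathbb R^{k-3}$ and an orthogonal line field. On the boundary circle this line field would be $\mathbb R\sqrt z$, which is not orientable. But every line bundle over a disk is trivial. Hence $E$ lies on no $C^1$ submanifold, which proves Theorem 1.2(ii).

Let $E_j$ be a finite $1/j$-dense subset of $E$. Then $\rho(E_j)\to0$. Otherwise (3.2), (3.3) and the Arzelà–Ascoli argument would produce a field of planes of the kind just excluded.

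On the other hand, let $S\subset E$ have at most $q$ points. Among the scales $r=100^{-l}\rho_{\rm loc}(E)$, $1\le l\le q^2$, there is one for which no distance in $S$ lies in $[r,100r)$. Then $S$ splits into clusters of diameter less than $r$, at mutual distance at least $100r$. Take a piece of radius $10r$ of a sheet through each cluster. The union of these pieces shows that $\rho(S)\ge c(q)$. This completes the proof of Theorem 1.3. ∎

## 7. Algorithms: proof of Theorem 1.5.

We use the following result, proved in [FK] for $p=\infty$ and in [FIL2] for $k<p<\infty$. The $W^m_p(\mathbb R^k)$ trace norm of a function given at $N\ge2$ points can be computed up to a constant factor in $CN\log N$ operations.

**7.1. The local computation.** Rescale so that the given radius equals a large constant $R$, chosen after $\varepsilon$. Put $R'=\varepsilon^{1/\alpha}R$.

By sorting the points into unit cubes, we construct the net $\{x_i\}$ and the complex $\mathcal K$ in $CN\log N$ operations. The vectors $\mu^\sigma$ may be taken from a finite net.

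For each vertex $x_i$, and each $\Pi$ in a fixed $\varepsilon$-net of $\mathbb G$, compute $\lambda(x_i,R',\Pi)$ up to a constant factor. Each point of $E$ takes part in boundedly many of these computations, so their total cost is $CN\log N$. Let $\mathcal N_i$ be the set of those $\Pi$ for which the computed value is at most $C\varepsilon$. By Lemma 3.3, for suitable constants:

- every plane of $\mathcal A_R(x_i)$ lies within $\varepsilon$ of $\mathcal N_i$;
- every plane of $\mathcal N_i$ lies within $C_1\varepsilon$ of $\mathcal A_{cR'}(x_i)$, where $C_1\ge1$.

If some $\mathcal N_i$ is empty, then $\bar\rho(E)\le\rho(E)\le R$, and we stop. Otherwise $\rho_{\rm loc}(E)\ge c$ by (3.2). In view of Theorem 1.2(i), this proves Theorem 1.5(i), except for $\bar\rho$ with $(k,n)=(2,3)$.

For the remaining cases choose $T_i\in\mathcal N_i$. Call $x_i$ *stiff* if $\operatorname{diam}\mathcal N_i\le3C_1\varepsilon$, and *flexible* otherwise.

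At a flexible vertex, Lemma 3.5 provides a subspace $L_i$ of dimension $k-1$. If $R$ is large enough, all planes containing $L_i$ are admissible at $x_i$. Applying (A1) to two of them, we find that $E\cap B(x_i,10)$ lies within $O(\varepsilon)$ of $x_i+L_i$. Consequently:

**(A4)** A simplex $\sigma$ with a flexible vertex $x_i$ has dimension at most $k-1$. If $\dim\sigma=k-1$, then $\|L_\sigma-L_i\|=O(\varepsilon)$, and all planes containing $L_\sigma$ are admissible at $x_i$.

At a stiff vertex we have the following instead.

**(A5)** If $M\supset E$ is $R$-regular at the points of $E$ and $x_i$ is stiff, then $\|T_{x_i}M-T_i\|=O(\varepsilon)$.

**7.2. Compact surfaces in $\mathbb R^3$.** Check whether unit normals $\nu_i\perp T_i$ can be chosen at the stiff vertices so that $|\nu_i-\nu_j|\le C\varepsilon$ on every edge with two stiff ends. This is a system of conditions on pairs of signs, and it is solved in linear time by traversing the graph.

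If $\bar\rho(E)>R$, such a choice exists. This follows from (A5), (3.3) and the fact that a compact surface in $\mathbb R^3$ is two-sided.

Conversely, suppose that the choice exists. Choose normals arbitrarily at the flexible vertices. On simplices whose vertices are all stiff, define $T$ by segments and coning, and carry the normal along.

By (A4), an edge $\sigma$ with a flexible end lies in no triangle, and a half-turn about the line $L_\sigma$ is a loop of admissible planes. By (A3) this loop passes within $O(\varepsilon)$ of the planes at the ends of $\sigma$. It reverses the normal. So on $\sigma$ we may use a segment, preceded by this loop if necessary, to join the two chosen normals. Proposition 5.2 gives $\bar\rho(E)\ge c$.

**7.3. Three-dimensional manifolds.** Let $k=3$. First check that $\|T_i-T_j\|\le C\varepsilon$ on all edges with two stiff ends. If this fails, then $\rho(E)\le R$ by (A5).

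Call a triangle *soft* if it has a flexible vertex. By (A4) it is a maximal simplex. Call an edge *soft* if it has a flexible end and lies in a triangle. For a soft triangle $\tau$, put
$$\mathbb P_\tau=\{T\in\mathbb G:T\supset L_\tau\}\cong\mathbb{RP}^{n-3}.$$
By (A3) and (A4), all planes of $\mathbb P_\tau$ are admissible at the vertices of $\tau$, and all admissible planes lie within $O(\varepsilon)$ of $\mathbb P_\tau$. Homotopy classes below are taken in a fixed tubular neighbourhood of $\mathbb P_\tau$. Its fundamental group is $\mathbb Z$ if $n=4$, and $\mathbb Z/2$ if $n\ge5$.

If two triangles share a soft edge, their spaces $\mathbb P_\tau$ are $O(\varepsilon)$-close by (A4). So their fundamental groups are canonically identified. Fix a generator for each soft triangle and for each soft edge.

On every edge take a segment joining the planes $T_i$ at its ends. The boundary of a soft triangle $\tau$ then gives a class $o_\tau$, which can be computed in a bounded number of operations. Inserting $\xi_e$ copies of the generating loop along each soft edge $e$ changes this class to $o_\tau+\sum_{e\subset\tau}\pm\xi_e$. We consider the system
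$$o_\tau+\sum_{e\subset\tau,\ e\text{ soft}}\pm\,\xi_e=0\qquad(\tau\text{ soft}).\tag{7.1}$$
For $n=4$ we add the bounds $|\xi_e|\le C_3$, with a sufficiently large constant $C_3$.

*If $\rho(E)>R$, the system is solvable.* Take $M\supset E$ that is $R$-regular at the points of $E$. On each edge $\{x_i,x_j\}$ use the path of three segments
$$T_i\to T_{x_i}M\to T_{x_j}M\to T_j ,$$
with the same segment at $x_i$ for all edges at $x_i$. These paths are admissible and have bounded length. By (3.3), the boundary of every soft triangle is now null-homotopic.

On an edge with two stiff ends, the new path and the old segment both lie in a ball of radius $O(\varepsilon)$, by (A5). So they are homotopic. On a soft edge they differ by a bounded multiple $\xi_e$ of the generator. These multiples solve (7.1).

*If the system is solvable, then $\rho(E)\ge c$.* Modify the paths on the soft edges by the solution, taking $\xi_e\in\{0,1\}$ when $n\ge5$. The boundary of each soft triangle becomes a null-homotopic $C$-Lipschitz loop within $O(\varepsilon)$ of $\mathbb P_\tau$.

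Project this loop to $\mathbb P_\tau$ across a collar, and lift it to the universal cover, which is $\mathbb R$ or a sphere of dimension at least $2$. There it has a $C$-Lipschitz filling. In the case of a sphere, this holds because a $C$-Lipschitz loop misses a ball of radius $c$. Thus $T$ extends over the soft triangles with admissible values.

All remaining simplices of dimension at least $2$ have only stiff vertices, and we fill them by coning. Proposition 5.2 applies.

It remains to solve (7.1), which has $O(N)$ equations and unknowns. For $n\ge5$ it is a linear system over $\mathbb Z/2$.

For $n=4$, Lemma 5.1(iii) shows that each unknown occurs in at most two equations, with coefficients $\pm1$. Edmonds and Johnson [EJ] proved that an integer linear program with bounded variables can be solved in polynomial time if the absolute values in each column of its integer matrix sum to at most $2$. This completes the proof of Theorem 1.5. ∎

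## 8. Hardness: proof of Theorem 1.6.

We reduce from the following problem. Given four-element subsets $S_1,\dots,S_W$ of $\{1,\dots,V\}$, decide whether there are signs $s_i=\pm1$ with
$$\sum_{i\in S_j}s_i=0\qquad(j=1,\dots,W).\tag{8.1}$$
One-in-three satisfiability without negations is NP-complete [Sc]. Adding one new variable to all its clauses turns it into (8.1), so this problem is NP-complete as well.

**8.1. The set $E$.** Let $L$ be a large integer, and put $\delta=1/L$ and $D=VL^2$. Define
$$P=[0,2V+1]\times[0,3]\ \setminus\ \bigcup_{i=1}^V(2i-1,2i)\times(1,2),\qquad A=P\times[0,WD]\subset\mathbb R^3 .$$
The lateral boundary $\partial P\times[0,WD]$ consists of an outer wall and $V$ *columns*. We call the unit square $[2i-1,2i]\times\{1\}\times[z,z+1]$ on column $i$ *charged* if $z$ is an integer with $(j-1)D\le z<jD$ and $i\in S_j$ for some $j$.

Define a nonvanishing $C^m$ field $h$, with values in $\mathbb R^3$, on the lateral boundary. On a charged square, let $u\in\mathbb R^2$ be the position relative to its centre, and put
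$$h=(u_1\beta,\ u_2\beta,\ 1-2\beta),\qquad\beta=(1-16|u|^2)_+^{m+1}.$$
Elsewhere put $h=e_3$. On a charged square, $\hat h=h/|h|$ equals $e_3$ near the boundary. It takes the value $-e_3$ only at the centre, which is a regular point. Hence it has degree $d_0=\pm1$, the same for all charged squares.

For $k\ge5$, write $\mathbb R^n=\mathbb R^3\times\mathbb R^{k-5}\times Y$, where $Y=\mathbb R^{n-k+2}\supset\mathbb R^3$. The set $E$ consists of the following points.

- For each $x\in A\cap\delta\mathbb Z^3$: the point $(x,0,0)$ and the points $(x,\delta e_l,0)$, $l\le k-5$.
- For each such $x$ on the lateral boundary: the points $(x,0,\delta\,h(x)\times e_l)$, $l=1,2,3$.

For $(k,n)=(4,6)$, write $\mathbb R^6=\mathbb R^3\times Y$ with $Y=\mathbb R^3$. Take the points $(x,0)$ for $x\in A\cap\delta\mathbb Z^3$, and also $(x,\delta h(x))$ when $x$ is on the lateral boundary.

In both cases the points are rational, and $N=\#E\le CV^2WL^5$.

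**8.2. If (8.1) is solvable, then $\rho(E)\ge c$.** We first construct a $C$-Lipschitz map $\mathbf n_1:A\to S^2$.

On column $i$, let $\mathbf n_1=\hat h$ if $s_i=1$, and $\mathbf n_1=(-\hat h_1,\hat h_2,\hat h_3)$ if $s_i=-1$. Its degree on a charged square of this column is $s_id_0$.

Consider a row of unit cubes $[0,2V+1]\times[0,1]\times[z,z+1]$. It is adjacent to four charged squares, and by (8.1) their degrees sum to zero. On the rest of the boundary of the row put $\mathbf n_1=e_3$.

On each face between consecutive cubes of the row, place one of five fixed smooth maps, equal to $e_3$ near the boundary of the face and of degrees $-2,\dots,2$. Choose the degrees according to the partial sums of the charges, so that the total degree on the boundary of each cube is zero. The map then extends over each cube. Only finitely many boundary maps occur, so the Lipschitz constants are bounded. Outside these rows put $\mathbf n_1=e_3$.

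Let $f=\pi(1-d_-)_+$, where $d_-$ is the distance to the union of the columns with $s_i=-1$. Let $\mathbf n(x)$ be the vector $\mathbf n_1(x)$ rotated about $e_1$ through the angle $f(x)$. Then $\mathbf n$ is $C$-Lipschitz. It equals $s_i\hat h$ on column $i$ and $e_3$ on the outer wall.

We smooth $\mathbf n$ without changing these boundary values. Take a partition of unity near $A$ at a small fixed scale. To a support that meets the lateral boundary attach the corresponding field $\pm\hat h$, continued constantly in the normal direction. To any other support attach a nearby value of $\mathbf n$. Summing and normalizing gives a unit field, still denoted by $\mathbf n$, of bounded $C^m$ norm on a $c$-neighbourhood of $A$.

For $k\ge5$, the set
$$M=\{(x,x',y):\ y\in\mathbb R^3,\ \langle\mathbf n(x),y\rangle=0\}$$
is a two-sided hypersurface in $\mathbb R^{k+1}$. It contains $E$ and is $c$-regular at the points of $E$. By Corollary 4.2, $\rho(E)\ge\bar\rho(E)\ge c$.

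For $(k,n)=(4,6)$, take $M=\{(x,t\,\mathbf n(x)):t\in\mathbb R\}$.

**8.3. If $\rho(E)>C\delta$, then (8.1) is solvable.** Fix a small constant $\varepsilon$, and assume that $\delta\le\varepsilon$. Suppose that $M\supset E$ is $\varepsilon^{-1/\alpha}\delta$-regular at the points of $E$.

Let $k\ge5$. By (3.2), the tangent plane of $M$ at $(x,0,0)$ lies within $O(\varepsilon)$ of a plane $\mathbb R^3\times\mathbb R^{k-5}\times\zeta_x$, where $\zeta_x\subset Y$ has dimension $2$. For $(k,n)=(4,6)$, the tangent plane is similarly close to the sum of $\mathbb R^3$ and a line in $Y$. In that case let $\zeta_x$ be the orthogonal complement of this line in $Y$.

In both cases (3.3) shows that the subspaces $\zeta_x$ at neighbouring grid points differ by $O(\varepsilon)$. On the lateral boundary, (3.2) shows that $\zeta_x$ is within $O(\varepsilon)$ of $h(x)^\perp\subset\mathbb R^3$. There we replace $\zeta_x$ by $h(x)^\perp$.

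Average the projections $\zeta_x$ with a smooth partition of unity whose members are supported in the cubes $x+(-\delta,\delta)^3$, and take the spectral projection belonging to the eigenvalues near $1$. We obtain a smooth bundle $\zeta$ of rank $2$ over $A$ with
$$|\nabla\zeta|\le C\varepsilon/\delta .$$
On the lateral boundary, $\zeta$ is within $O(\varepsilon)$ of $h^\perp$. It equals $e_3^\perp$ outside the charged squares and near their edges.

The group $H_1(A)$ is generated by the loops around the columns at height $0$, and $\zeta$ is constant along them. Hence $\zeta$ is orientable. Fix an orientation. Each column is connected, so on column $i$ this orientation differs by a constant sign $s_i$ from the orientation of $h^\perp$ defined by $h$.

Let $\Omega$ be the Euler form of $\zeta$ for the connection induced from $Y$. It is closed, and $|\Omega|\le C|\nabla\zeta|^2$. It vanishes on the lateral boundary outside the charged squares.

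On a charged square of column $i$, the bundle $\zeta$ is homotopic relative to the boundary to $h^\perp=\hat h^*TS^2$. So the integral of $\Omega$ over this square equals $2d_0s_i$.

Apply Stokes' theorem to the slab $P\times[(j-1)D,jD]$. Its top and bottom have area at most $CV$. Therefore
$$2D\,\Big|\sum_{i\in S_j}s_i\Big|\le CV\varepsilon^2\delta^{-2}=C\varepsilon^2D .$$
For small $\varepsilon$ the integer $\sum_{i\in S_j}s_i$ must vanish. Thus the signs $s_i$ solve (8.1).

**8.4. Conclusion.** We have shown that $\rho(E)\ge c$ if (8.1) is solvable, and that $\rho(E)\le C/L$ if it is not. In the first case also $\bar\rho(E)\ge c$ when $k\ge5$.

Take $L=L_0(VW)^a$, where the integers $L_0$ and $a$ are large in terms of $\gamma$. Since $N\le CV^2WL^5$, we then have $C/L\le cN^{-1/5+\gamma}$. The construction of $E$ takes polynomial time. Theorem 1.6 is proved. ∎
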